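\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

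\title[Mapping class groups and the homology of diffeomorphism groups]{Homology of discrete diffeomorphism groups of surfaces as faithful mapping class group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a closed oriented surface of genus at least two acts faithfully on the rational homology of the discrete group of diffeomorphisms isotopic to the identity. In fact, every automorphism of this group that acts trivially on its homology is inner. The detecting classes are traces of iterated integrals, along closed curves, of the two Godbillon--Vey forms of codimension two. The same method shows that the mapping class group acts faithfully on the homology of configuration spaces of points of two colours.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\Sigma$ is either the closed oriented surface $\Sigma_g$ of genus $g\ge 2$, or the surface $\Sigma_{g,1}=\Sigma_g-\mathring{D}$ of genus $g\ge 1$ obtained by removing an open disc. Let $\Diff_\partial(\Sigma)$ be the group of $C^\infty$-diffeomorphisms that are the identity near $\partial\Sigma$. Isotopy classes of the orientation preserving ones form the \textit{mapping class group} $\MCG(\Sigma)$. Homology has rational coefficients unless others are shown.

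Write $G(\Sigma)$ for the identity component of $\Diff_\partial(\Sigma)$, regarded as a \textit{discrete} group. Its homology is dual to the characteristic classes of flat $\Sigma$-bundles whose holonomy is isotopic to the identity. Inner automorphisms act trivially on group homology, so conjugation makes $H_*(G(\Sigma))$ a representation of $\MCG(\Sigma)$.

\begin{question}\label{qu:main}
Which mapping classes act trivially on $H_*(G(\Sigma))$?
\end{question}

\subsection{Diffeomorphism groups}
For homeomorphisms and for $C^1$-diffeomorphisms, the analogue of $G(\Sigma)$ is acyclic \cite{Thurston,McDuff,Tsuboi}, so every mapping class acts trivially. In the smooth case $H_*(G(\Sigma))$ is not known, but Thurston identified it with the homology of a space of sections over $\Sigma$.

Stavrou \cite{Stavrou} computed the action on the homology of a simpler section space, the space of maps from $\Sigma_{g,1}$ to an even sphere that are constant on the boundary. There the Torelli group acts non-trivially for $g\ge2$, but the next term of the Johnson filtration acts trivially. The answer to Question \ref{qu:main} is very different.

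\begin{theorem}[Theorem \ref{thm:diff}]\label{thm:introdiff}
For $g\ge 2$, the group $\MCG(\Sigma_g)$ acts faithfully on $H_*(G(\Sigma_g))$. For $g\ge1$, the kernel of the action of $\MCG(\Sigma_{g,1})$ on $H_*(G(\Sigma_{g,1}))$ is generated by the boundary Dehn twist.
\end{theorem}

The closed case can be stated purely in terms of the abstract group $G(\Sigma_g)$.

\begin{corollary}[Corollary \ref{cor:inner}]
For $g\ge 2$, an automorphism of $G(\Sigma_g)$ is inner if and only if it acts trivially on rational homology.
\end{corollary}

Let $\pi=\pi_1(\Sigma_g)$, with lower central series $\pi^{(0)}=\pi$ and $\pi^{(k)}=[\pi,\pi^{(k-1)}]$. The \textit{Johnson filtration} consists of the kernels $J(k)$ of the maps $\MCG(\Sigma_g)\to\Out(\pi/\pi^{(k)})$, so $J(1)$ is the Torelli group. We give an explicit degree in which each term acts.

\begin{theorem}[Theorem \ref{thm:johnson}]
For $g\ge 3$ and $k\ge 1$, the group $J(k)$ acts non-trivially on $H_{8k+8}(G(\Sigma_g))$.
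\end{theorem}

We do not compute $H_*(G(\Sigma))$, nor the kernel of the action in each separate degree.

\subsection{Configuration spaces}
Let $F_n(\Sigma)$ be the space of $n$ distinct ordered points in the interior of $\Sigma$. The \textit{two-coloured configuration spaces} are
$$C_{a,b}(\Sigma)=F_{a+b}(\Sigma)/(\mathfrak{S}_a\times\mathfrak{S}_b).$$
With one colour, that is for $b=0$, the second Johnson subgroup of $\MCG(\Sigma_{g,1})$ acts trivially on homology \cite{Stavrou}. A second colour is enough to see everything.

\begin{theorem}[Theorem \ref{thm:colours}]\label{thm:introcolours}
Theorem \ref{thm:introdiff} also holds with $\bigoplus_{a,b\ge0}H_*(C_{a,b}(\Sigma))$ in place of $H_*(G(\Sigma))$.
\end{theorem}

The action on the homology of $F_n(\Sigma)$ has been compared with the Johnson filtration in \cite{BMW,BS,LS,StavrouKernels}, following Moriyama \cite{Moriyama}. Recently Dupont and Hain \cite{DH} proved that, for closed and once-punctured surfaces of genus at least two, the action on the cohomology of all the ordered configuration spaces together is faithful. Theorem \ref{thm:introcolours} strengthens this: the $\mathfrak{S}_n$-isotypic components with at most two rows suffice.

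\subsection{The method}
The two Godbillon--Vey forms of a codimension two foliation have a $1$-form as a common factor, so all their products vanish. Any combination of them with matrix coefficients therefore behaves like a flat connection. The trace of its holonomy along a closed curve $\gamma$ is a characteristic class of foliated $\Sigma$-products.

For each homomorphism $\phi$ from $\pi$ to a free group, Thurston's theorem provides cycles on which these classes compute the trace of $\phi(\gamma)$ in a Schottky group. A mapping class acting trivially on homology must then preserve the kernel of every $\phi$, and we deduce that it is trivial.

The holonomy forms of Section \ref{sec:holonomy} are Chen's iterated integrals \cite{Chen}, and their traces are known as generalised Wilson loops (see \cite{AZ}). Detecting Whitehead products in Haefliger's classifying space by secondary classes goes back to Haefliger \cite{HaefligerWhitehead} and Hurder \cite{Hurder}. The new step here is to combine these tools with the free quotients of the surface group.

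\section{Holonomy classes on loop spaces}\label{sec:holonomy}
Fix $d\ge 2$. Let $W=S^d\vee S^d$, and let $\F$ be the free group on $x_1,x_2$. We write $\Omega Y$ and $LY$ for the based and free loop spaces of $Y$. Given a based map $\sigma:W\to Y$, each word $w\in\F$ defines, by concatenating and reversing loops, homotopy classes of maps
$$w_\Omega:(\Omega W)^2\to\Omega W\to\Omega Y\qquad\text{and}\qquad w_L:(\Omega W)^2\to\Omega Y\to LY.$$
In this section we give a condition under which homology tells these maps apart.

\begin{definition}\label{def:detected}
The map $\sigma$ is \textit{detected by forms} if there are $y_1,y_2\in H^d(Y;\R)$ with the following properties.
\begin{enumerate}
\item The classes $\sigma^*y_1,\sigma^*y_2$ are dual to the two spheres of $W$.
\item For every map $j:K\to Y$ from a finite CW complex, there are a smooth manifold $N$, a map $e:K\to N$ and closed $d$-forms $\theta_1,\theta_2$ on $N$ such that
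$$e^*[\theta_a]=j^*y_a\quad\text{and}\quad\theta_a\wedge\theta_b=0\qquad\text{for all }a,b\in\{1,2\}.$$
\end{enumerate}
\end{definition}

\subsection{The holonomy form}
Let $\theta_1,\theta_2$ be closed $d$-forms on a manifold $N$, with all products zero. Let $E$ be a finite-dimensional $\Z/2$-graded real vector space, and let $X_1,X_2\in\End(E)$ have parity $d-1$. We work in the graded tensor product of differential forms with $\End(E)$. There
$$\theta=\theta_1X_1+\theta_2X_2$$
is odd and satisfies $d\theta=0$ and $\theta^2=0$. The supertrace is denoted by $\str$. It is the ordinary trace if $E$ is purely even.

Let $\ell:B\times[0,1]\to N$ be a smooth family of paths, where $B$ is a manifold or a simplex. Write
$$\ell^*\theta=dt\,A(t)+C(t),$$
where $A(t)$ and $C(t)$ are $\End(E)$-valued forms on $B$, respectively even and odd. Let $U(t)$ be the solution of $U'=UA$ with $U(0)=1$, and set $\hol(\ell)=U(1)$. This form is natural in $B$. It turns concatenation of paths into multiplication, and reversal into inversion.

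\begin{lemma}\label{lem:closed}
For a family of based loops, $\hol(\ell)$ is closed. For a family of free loops, $\str\hol(\ell)$ is closed.
\end{lemma}
\begin{proof}
The $dt$-components of $d\theta=0$ and $\theta^2=0$ give $d_BA=C'$ and $AC=CA$. Put $\Delta=d_BU-UC+C(0)U$. Then $\Delta(0)=0$ and
$$\Delta'=(d_BU)A+U\,d_BA-UAC-UC'+C(0)UA=\Delta A.$$
Hence $\Delta=0$, and so
$$d_B\hol(\ell)=\hol(\ell)\,C(1)-C(0)\hol(\ell).$$
For based loops, $C(0)=C(1)=0$. For free loops, $C(0)=C(1)$, so the right hand side is a supercommutator and has zero supertrace.
\end{proof}

Smooth families over simplices compute the singular homology of $\Omega N$ and $LN$. Integration and Stokes' theorem therefore give classes
\begin{equation}\label{eq:classes}
[\hol]\in\prod_iH^i(\Omega N;\R)\otimes\End(E),\qquad[\str\hol]\in\prod_iH^i(LN;\R).
\end{equation}

\subsection{Test cycles}
Let $\beta_a:S^{d-1}\to\Omega W$ be adjoint to the inclusion of the $a$-th sphere. We define a closed even-dimensional manifold $M$, maps $\rho_a:M\to\Omega W$ and even endomorphisms $T_a$ as follows.
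\begin{itemize}
\item For $d$ odd, $M=S^{d-1}$, $\rho_a=\beta_a$ and $T_a=X_a$.
\item For $d$ even, $M=S^{d-1}\times S^{d-1}$, the loop $\rho_a(p,p')$ is the commutator of $\beta_a(p)$ and $\beta_a(p')$, and $T_a=X_a^2$.
\end{itemize}
For $m,n\ge0$, let $z_{m,n}\in H_*((\Omega W)^2)$ be the image of the fundamental class under
$$M^m\times M^n\to(\Omega W)^2,\qquad(p,q)\mapsto\big(\rho_1(p_1)\cdots\rho_1(p_m),\ \rho_2(q_1)\cdots\rho_2(q_n)\big).$$
For $w\in\F$, define $c_{m,n}(w)\in\End(E)$ by the everywhere convergent expansion
$$w(e^{s_1T_1},e^{s_2T_2})=\sum_{m,n\ge0}c_{m,n}(w)\,s_1^ms_2^n.$$

\begin{lemma}\label{lem:coefficients}
Let $\sigma$ be detected by forms and let $w,w'\in\F$. The following hold for every choice of $E,X_1,X_2$.
\begin{enumerate}
\item If $w_\Omega$ and $w'_\Omega$ agree on $z_{m,n}$, then $c_{m,n}(w)=c_{m,n}(w')$.
\item If $w_L$ and $w'_L$ agree on $z_{m,n}$, then $\str c_{m,n}(w)=\str c_{m,n}(w')$.
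\end{enumerate}
\end{lemma}
\begin{proof}
By CW approximation, we may assume that $\sigma$ is the inclusion of a subcomplex of a CW complex. A singular chain in $\Omega Y$ or $LY$ sweeps out a compact subset of $Y$. So the assumed equality already holds in $H_*(\Omega K)$ or $H_*(LK)$ for some finite subcomplex $K\supset W$. Applying the map $e$ of Definition \ref{def:detected}, we may replace $Y$ by a manifold $N$ with forms $\theta_1,\theta_2$ dual to the two spheres. After a homotopy, the families $\beta_a$ are smooth in $N$ and constant near $t=0$ and $t=1$.

Since $A$ has form degree $d-1$, the holonomy of $\beta_a$ is $1+\int_0^1A\,dt$. Its cohomology class is $1+uX_a$ for a generator $u\in H^{d-1}(S^{d-1};\Z)$. If $d$ is even, then $u$ and $X_a$ are odd, and on $S^{d-1}\times S^{d-1}$ we get
$$(1+uX_a)(1+u'X_a)(1-uX_a)(1-u'X_a)=1-2uu'X_a^2.$$
In both parities, then, the holonomy of $\rho_a$ has class $1+vT_a$, where $v$ is a non-zero class of top degree on $M$.

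Let $s_1\in H^*(M^m\times M^n;\R)$ be the sum of the copies of $v$ on the first $m$ factors, and $s_2$ the sum of those on the last $n$. These copies are even and have square zero. By multiplicativity, the two loops defining $z_{m,n}$ have holonomy classes $e^{s_1T_1}$ and $e^{s_2T_2}$. The word $w$ in these loops therefore has holonomy class $w(e^{s_1T_1},e^{s_2T_2})$, whose integral over $M^m\times M^n$ is
$$m!\,n!\,\Big(\int_Mv\Big)^{m+n}c_{m,n}(w).$$
The scalar factor is non-zero and independent of $w$. Pairing the assumed equalities with the classes \eqref{eq:classes} proves the lemma.
\end{proof}

\subsection{Separating words}

\begin{proposition}\label{prop:words}
Let $\sigma$ be detected by forms and let $w,w'\in\F$.
\begin{enumerate}
\item If $w_\Omega$ and $w'_\Omega$ agree on homology, then $w=w'$.
\item If $w_L$ and $w'_L$ agree on homology, then $w$ and $w'$ have the same image in $\F/[\F,\F]$, and $w=1$ if and only if $w'=1$.
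\end{enumerate}
\end{proposition}
\begin{proof}
Choose traceless real $2\times2$ matrices $P,Q$, with $P$ diagonal and $Q$ diagonalisable over $\R$, such that $e^P$ and $e^Q$ freely generate a Schottky subgroup of $\SL_2(\R)$. Every non-trivial element of this group is hyperbolic, so
\begin{equation}\label{eq:schottky}
|\tr w(e^P,e^Q)|>2\qquad\text{for all }w\neq1.
\end{equation}
If $d$ is odd, take $E=\R^2$ purely even, with $X_1=P$ and $X_2=Q$. If $d$ is even, choose $S$ with $SQS^{-1}$ diagonal, and on $E=\R^{2|2}$ take the odd endomorphisms
$$X_1=\begin{pmatrix}0&I\\P&0\end{pmatrix},\qquad X_2=\begin{pmatrix}0&S^{-1}\\SQ&0\end{pmatrix}.$$
In this case $T_1=\diag(P,P)$ and $T_2=\diag(Q,SQS^{-1})$.

For (1), sum the equalities of Lemma \ref{lem:coefficients}(1) over all $m,n$. On the even part of $E$ this gives $w(e^P,e^Q)=w'(e^P,e^Q)$, so $w=w'$.

For (2), pull $y_a$ back to $LY\times S^1$ and integrate over $S^1$, obtaining a class in $H^{d-1}(LY;\R)$. Consider the cycle in $(\Omega W)^2$ that is $\beta_a$ in the $a$-th coordinate and constant in the other. On its image under $w_L$, this class evaluates, up to a fixed sign, to the exponent sum of $x_a$ in $w$. This proves the first assertion.

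Now suppose $w'=1$. Then $w\in[\F,\F]$ by what we just showed. If $d$ is even, $T_1$ and $T_2$ commute on the odd part of $E$, so $w(e^{T_1},e^{T_2})$ is the identity there. In both parities, summing the equalities of Lemma \ref{lem:coefficients}(2) therefore gives $\tr w(e^P,e^Q)=2$. By \eqref{eq:schottky}, $w=1$.
\end{proof}

\section{Mapping classes and spaces of lifts}\label{sec:lifts}
Both applications come from one statement about section spaces. In this section we fix
\begin{itemize}
\item a based fibration $\nu:Y\to Z$ with simply connected fibre $X$;
\item a based map $\sigma:W\to X$ whose composite into $Y$ is detected by forms;
\item a map $\tau:\Sigma\to Z$ sending the subsurface $\Sigma_{g,1}\subseteq\Sigma$ to the basepoint.
\end{itemize}
Let $\map_\partial(\Sigma,Y)$ be the space of maps sending $\partial\Sigma$ to the basepoint. Let
$$\iota:\Lift(\Sigma;Y)\hookrightarrow\map_\partial(\Sigma,Y)$$
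be the inclusion of the lifts of $\tau$. Each $f\in\Diff_\partial(\Sigma)$ acts on $\map_\partial(\Sigma,Y)$ by precomposition, which we denote by $f^\sharp$. If $\Sigma$ is closed, we allow $f$ to reverse orientation.

\begin{definition}
The diffeomorphism $f$ is \textit{invisible in degree $i$} if $f^\sharp\circ\iota$ and $\iota$ induce the same map on $H_i$.
\end{definition}

\begin{theorem}\label{thm:lifts}
Suppose that $f$ is invisible in all degrees. If $\Sigma=\Sigma_g$, then $f$ is isotopic to the identity. If $\Sigma=\Sigma_{g,1}$, then $f$ is isotopic to a power of the boundary twist.
\end{theorem}

We first pass from mapping classes to words, and then apply Proposition \ref{prop:words}.

\subsection{From free quotients to families of lifts}
In both cases $f$ induces an automorphism $f_*$ of $\pi=\pi_1(\Sigma_g)$. For $\Sigma_{g,1}$ we use the based space $\Sigma_{g,1}/\partial\cong\Sigma_g$. For $\Sigma_g$ we choose any representative of the outer automorphism.

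\begin{lemma}\label{lem:transfer}
Let $f$ be invisible in degree $i$, let $\phi:\pi\to\F$ be a homomorphism, and let $\gamma\in\pi$. Put $w=\phi(\gamma)$ and $w'=\phi(f_*\gamma)$. If $\Sigma=\Sigma_g$, then $w_L$ and $w'_L$ agree on $H_i$. If $\Sigma=\Sigma_{g,1}$, then $w_\Omega$ and $w'_\Omega$ agree on $H_i$.
\end{lemma}
\begin{proof}
Represent $\phi$ by a map $\phi:\Sigma_g\to S^1\vee S^1$ sending the disc $D$ to the wedge point. We define
$$\Phi:(\Omega W)^2=\map_*(S^1\vee S^1,W)\to\Lift(\Sigma;Y).$$
On $\Sigma_{g,1}$ the map $\tau$ is constant, so a lift is a map to $X$, and there we put $\Phi(h)=\sigma\circ h\circ\phi$. This sends $\partial D$ to the basepoint. If $\Sigma$ is closed, we extend over $D$ by one fixed lift of $\tau|_D$ that is the basepoint on $\partial D$. Such a lift exists because $\pi_1(X)=0$.

Restriction to a loop $\gamma$ defines a map $\ev_\gamma$ from $\map_\partial(\Sigma,Y)$ to $LY$ in the closed case, and to $\Omega Y$ in the bordered case. Up to homotopy it depends only on the class $\gamma\in\pi$, and in the closed case only on its conjugacy class. Moreover $\ev_\gamma\circ f^\sharp\simeq\ev_{f_*\gamma}$.

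Every element of $\pi$ has a representative in $\Sigma_{g,1}$. Hence $\ev_\gamma\circ\iota\circ\Phi$ is homotopic to the word map of $w$, and $\ev_\gamma\circ f^\sharp\circ\iota\circ\Phi$ is homotopic to that of $w'$. By hypothesis these agree on $H_i$.
\end{proof}

\subsection{From free quotients to curves}
We use two results on surface groups.
\begin{enumerate}
\item[(B)] For $h\ge1$, the group $\pi_1(\Sigma_h)$ is fully residually free, and hence so is $\pi_1(\Sigma_h)*\Z$ \cite{GBaumslag,BBaumslag}. As every finitely generated free group embeds in $\F$, each non-trivial element of these groups survives under some homomorphism to $\F$.
\item[(M)] Two elements of $\pi_1(\Sigma_g)$ with the same normal closure are conjugate up to inversion \cite{Bogopolski}. We only need the case of simple closed curves, proved in \cite{BKZ}.
\end{enumerate}
The standard facts on mapping class groups used below can be found in \cite{FM}.

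\begin{proof}[Proof of Theorem \ref{thm:lifts}]
Let $\Sigma=\Sigma_{g,1}$. By Lemma \ref{lem:transfer} and Proposition \ref{prop:words}(1), we have $\phi\circ f_*=\phi$ for every $\phi:\pi\to\F$. By (B), $f_*$ is the identity. The kernel of the action of $\MCG(\Sigma_{g,1})$ on $\pi$ is generated by the boundary twist, which finishes this case.

Now let $\Sigma=\Sigma_g$. Apply Lemma \ref{lem:transfer} and Proposition \ref{prop:words}(2) to the homomorphisms $\pi\to\langle x_1\rangle\subset\F$. This shows that $f$ acts trivially on $H_1(\Sigma_g;\Z)$, and in particular that $f$ preserves orientation. Applied to an arbitrary $\phi$, the same results give
\begin{equation}\label{eq:kernels}
f_*(\ker\phi)=\ker\phi\qquad\text{for all }\phi:\pi\to\F.
\end{equation}

Let $\alpha\in\pi$ represent a non-separating simple closed curve, and let $N_\alpha$ be its normal closure. Taking $\alpha$ as a generator in a standard presentation of $\pi$, we see that
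$$\pi/N_\alpha\cong\pi_1(\Sigma_{g-1})*\Z.$$
By (B), the subgroup $N_\alpha$ is an intersection of kernels of homomorphisms to $\F$. So \eqref{eq:kernels} gives $f_*(N_\alpha)=N_\alpha$, and by (M) the element $f_*\alpha$ is conjugate to $\alpha^{\pm1}$.

Thus $f$ fixes the isotopy class of every non-separating simple closed curve. Its mapping class commutes with the Dehn twists about these curves, which generate $\MCG(\Sigma_g)$, so it is central. The centre is trivial for $g\ge3$. For $g=2$, its only non-trivial element is the hyperelliptic involution, which acts by $-1$ on $H_1(\Sigma_2;\Z)$. Hence $f$ is isotopic to the identity.
\end{proof}

\section{Homology of diffeomorphism groups}\label{sec:diff}
Let $B\Gamma_2$ be the classifying space of smooth Haefliger structures of codimension two \cite{Haefliger}. We take $Y=B\Gamma_2$, with the normal bundle map
$$\nu:B\Gamma_2\to B\GL_2(\R)$$
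made into a fibration. Its fibre is $X=\overline{B\Gamma}_2$. Let $\tau$ classify the tangent bundle of $\Sigma$. Since $\Sigma_{g,1}$ is parallelisable, we may take $\tau$ to be constant on it. Write $G=G(\Sigma)$.

\subsection{The topological input}
The identity component of $\Diff_\partial(\Sigma)$ is contractible as a topological group \cite{EE,ES}. Hence the universal flat bundle $\mathcal{E}=EG\times_G\Sigma$ has a trivialisation $t:BG\times\Sigma\to\mathcal{E}$ as a bundle with that structure group, unique up to homotopy. Equivalently, $BG$ is the classifying space of foliated $\Sigma$-products.

The bundle $\mathcal{E}$ carries a horizontal Haefliger structure, classified by a map $\kappa:\mathcal{E}\to B\Gamma_2$. Its normal bundle is the vertical tangent bundle, so we may regard $\kappa\circ t$ as a family of lifts of $\tau$. We use the following two theorems.
\begin{enumerate}
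\item[(T)] (Mather--Thurston \cite{Thurston}; see also \cite{McDuff}.) The space $\overline{B\Gamma}_2$ is $3$-connected, and the adjoint $\lambda:BG\to\Lift(\Sigma;B\Gamma_2)$ of $\kappa\circ t$ is a homology isomorphism.
\item[(R)] (Rasmussen \cite{Rasmussen}.) The two Godbillon--Vey classes $h_1c_1^2$ and $h_1c_2$ in $H^5(B\Gamma_2;\R)$ are linearly independent.
\end{enumerate}
In the bordered case of (T), the lifts are prescribed on $\partial\Sigma$ by the foliation of $\Sigma$ by points. This boundary value is a loop in the simply connected space $\overline{B\Gamma}_2$, and we deform it once and for all to the basepoint.

\begin{lemma}\label{lem:gv}
There is a based map $\sigma:S^5\vee S^5\to\overline{B\Gamma}_2$ whose composite into $B\Gamma_2$ is detected by forms.
\end{lemma}
\begin{proof}
Let $B\Gamma_2^+$ be the transversely oriented double cover. The three maps
$$\pi_5(\overline{B\Gamma}_2)\otimes\Q\to H_5(\overline{B\Gamma}_2)\to H_5(B\Gamma_2^+)\to H_5(B\Gamma_2)$$
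are surjective. The first is onto by the Hurewicz theorem and (T), and the last by the transfer. For the middle map, use the Serre spectral sequence over $B\GL_2^+(\R)\simeq\mathbb{CP}^\infty$. The base has only even homology and the fibre has $H_1=H_3=0$, so $E^2_{0,5}$ is the only entry of total degree $5$.

By (R), there are therefore two elements of $\pi_5(\overline{B\Gamma}_2)$ on which $h_1c_1^2$ and $h_1c_2$ have an invertible matrix of periods. These elements define $\sigma$. Let $y_1,y_2$ be the linear combinations of the two classes that are dual to them.

It remains to check Definition \ref{def:detected}(2). A Haefliger structure on a finite complex $K$ is, up to concordance, induced by a map $e:K\to N$ to a manifold with a smooth codimension two foliation. To obtain $N$, thicken $K$ to a manifold and take the graph of the structure \cite{Haefliger}.

We recall how the classes are represented on $N$ \cite{Bott}. Let $c_1$ and $c_2$ be the trace and determinant of the curvature of a Bott connection on the normal bundle. Comparison with a metric connection gives a $1$-form $h_1$ with $dh_1=c_1$. The forms $h_1\wedge c_1^2$ and $h_1\wedge c_2$ are closed by Bott's vanishing theorem, and represent the two classes. Hence $y_1$ and $y_2$ are represented by closed forms divisible by $h_1$. All their products vanish because $h_1\wedge h_1=0$.
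\end{proof}

\begin{lemma}\label{lem:equivariance}
If conjugation by $f\in\Diff_\partial(\Sigma)$ acts trivially on $H_i(G)$, then $f$ is invisible in degree $i$.
\end{lemma}
\begin{proof}
Let $c_f:G\to G$ be conjugation by $f$. Define $\hat f:\mathcal{E}\to\mathcal{E}$ by
$$\hat f[p,x]=[Ec_f(p),f(x)].$$
The germs of $f$ identify the horizontal Haefliger structure with its pullback under $\hat f$. This identification is the identity near the boundary. So $\kappa\circ\hat f\simeq\kappa$, relative to the boundary of the fibres.

The maps $\hat f\circ t$ and $t\circ(Bc_f\times f)$ both cover $Bc_f$. They differ by a map from $BG$ to the contractible identity component of $\Diff_\partial(\Sigma)$, so they are homotopic relative to the boundary. Thus $\kappa\circ t\circ(Bc_f\times f)\simeq\kappa\circ t$. Taking adjoints gives
$$f^\sharp\circ\iota\circ\lambda\circ Bc_f\simeq\iota\circ\lambda.$$
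On $H_i$, the map $Bc_f$ is the identity by assumption, and $\lambda$ is onto by (T). So $f^\sharp\circ\iota$ and $\iota$ agree on $H_i$.
\end{proof}

\subsection{The kernel of the action}

\begin{theorem}\label{thm:diff}
The action of $\MCG(\Sigma)$ on $H_*(G(\Sigma))$ is faithful for $\Sigma=\Sigma_g$, $g\ge2$. For $\Sigma=\Sigma_{g,1}$, $g\ge1$, its kernel is generated by the boundary twist.
\end{theorem}
\begin{proof}
By (T) and Lemma \ref{lem:gv}, we are in the setting of Section \ref{sec:lifts}. By Lemma \ref{lem:equivariance}, an element of the kernel is invisible in all degrees. Theorem \ref{thm:lifts} shows that the kernel is no larger than stated.

Conversely, every class in $H_*(G(\Sigma_{g,1}))$ comes from a finitely generated subgroup. All elements of this subgroup are the identity on a common collar of the boundary. A boundary twist supported in that collar commutes with them, so it fixes the class.
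\end{proof}

\begin{corollary}\label{cor:inner}
For $g\ge2$, every automorphism of $G(\Sigma_g)$ that acts trivially on $H_*(G(\Sigma_g))$ is inner.
\end{corollary}
\begin{proof}
By Filipkiewicz's theorem \cite{Filipkiewicz}, every automorphism of $G(\Sigma_g)$ is conjugation by a diffeomorphism $f$, possibly orientation reversing. Lemma \ref{lem:equivariance} and Theorem \ref{thm:lifts} apply to all such $f$, and give $f\in G(\Sigma_g)$.
\end{proof}

\section{Configuration spaces with two colours}\label{sec:colours}

\begin{theorem}\label{thm:colours}
The action of $\MCG(\Sigma)$ on $\bigoplus_{a,b\ge0}H_*(C_{a,b}(\Sigma))$ is faithful for $\Sigma=\Sigma_g$, $g\ge2$. For $\Sigma=\Sigma_{g,1}$, $g\ge1$, its kernel is generated by the boundary twist.
\end{theorem}
\begin{proof}
Let $\xi$ be the universal oriented plane bundle over $Z=B\GL_2^+(\R)$. Let $Y$ be the fibrewise smash product of its fibrewise one-point compactification with $S^2\vee S^2$. The fibre is $X=S^4\vee S^4$, and we take $\sigma$ to be its identity map. Choose a bundle map $\bar\tau:T\Sigma\to\xi$ covering a map $\tau$ that is constant on $\Sigma_{g,1}$.

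We first check that $\sigma$ is detected by forms. Collapsing the section at infinity maps $Y$ to the wedge of two copies of the Thom space of $\xi\oplus\R^2$. Let $y_1,y_2$ be the pullbacks of the two Thom classes.

Given a finite complex $K\to Y$, replace $K$ by a homotopy equivalent manifold $N$. After a homotopy, the map from $N$ to the wedge lands in the Thom spaces over a finite-dimensional oriented Grassmannian. There each Thom class is represented by a compactly supported form $\omega\wedge\eta$, where $\omega$ is a Thom form of $\xi$ and $\eta$ is a compactly supported $2$-form on $\R^2$. Make the map smooth over a neighbourhood of the supports, and let $\theta_1,\theta_2$ be the pullbacks. They have disjoint supports, and their squares vanish because $\eta\wedge\eta=0$.

Next we relate the lifts to configurations. Composition with $\bar\tau$ identifies $\Lift(\Sigma;Y)$ with the space of sections, trivial on $\partial\Sigma$, of the bundle with fibres $(T_x\Sigma)^+\wedge(S^2\vee S^2)$. An orientation preserving diffeomorphism $f$ acts on sections by $f\cdot s=df\circ s\circ f^{-1}$. The equivariant splitting of Manthorpe and Tillmann \cite[Corollary 4.2]{MT}, used as in \cite[\S3.1]{Stavrou}, gives a $\MCG(\Sigma)$-equivariant isomorphism
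$$\widetilde H_*(\Lift(\Sigma;Y))\cong\bigoplus_{n\ge1}\widetilde H_*\big(F_n(\Sigma)_+\wedge_{\mathfrak{S}_n}(S^2\vee S^2)^{\wedge n}\big).$$
The $n$-th space on the right is the wedge, over $a+b=n$, of the Thom spaces of the complex bundles
$$F_n(\Sigma)\times_{\mathfrak{S}_a\times\mathfrak{S}_b}\mathbb{C}^n\to C_{a,b}(\Sigma).$$
Diffeomorphisms act on these by complex bundle maps, so the Thom isomorphisms are equivariant.

Now suppose that $f$ acts trivially on every $H_*(C_{a,b}(\Sigma))$. Then it acts trivially on $H_*(\Lift(\Sigma;Y))$. Since $\xi$ is universal, the bundle maps $\bar\tau\circ df$ and $\bar\tau$ are homotopic relative to the boundary. Hence $s\mapsto f^\sharp\iota(f\cdot s)$ is homotopic to $\iota$. So $f$ is invisible in all degrees, and Theorem \ref{thm:lifts} applies.

Finally, the boundary twist acts trivially because any cycle of configurations avoids some collar of the boundary.
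\end{proof}

\section{The action of the Johnson filtration}

\begin{theorem}\label{thm:johnson}
For $g\ge3$ and $k\ge1$, the group $J(k)$ acts non-trivially on $H_{8k+8}(G(\Sigma_g))$.
\end{theorem}
\begin{proof}
Let $V$ be a handlebody bounded by $\Sigma_g$, with $\pi_1(V)$ free on $x_1,\dots,x_g$. For $w\in\F=\langle x_1,x_2\rangle$, let $r_w$ be the automorphism $x_3\mapsto x_3w$ of $\pi_1(V)$. Let $\mu$ be the automorphism $x_2\mapsto x_1x_2x_1^{-1}$. Both fix the other generators. With the convention $[a,b]=aba^{-1}b^{-1}$, we have $[\mu,r_w]=r_{[x_1,w]}$. Put
$$w_1=[x_1,x_2],\qquad w_k=[x_1,w_{k-1}].$$

Every outer automorphism of $\pi_1(V)$ is induced by an orientation preserving diffeomorphism of $V$. Twists about meridians induce the trivial outer automorphism, and their products realise all symplectic automorphisms of $H_1(\Sigma_g;\Z)$ that induce the identity on $H_1(V;\Z)$ (see \cite{Hensel}). So $\mu$ and $r_{w_1}$, which act trivially on $H_1(V;\Z)$, are induced by elements $\tilde\mu$ and $f_1$ of the Torelli group that extend over $V$. The iterated commutator $f_k=[\tilde\mu,f_{k-1}]$ lies in $J(k)$ and induces the outer class of $r_{w_k}$.

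Let $\phi:\pi\to\pi_1(V)\to\F$ kill $x_3,\dots,x_g$, and let $\gamma\in\pi$ map to $x_3\in\pi_1(V)$. Then $\phi(\gamma)=1$, while $\phi((f_k)_*\gamma)$ is conjugate to $w_k$.

In Lemma \ref{lem:coefficients}, take $d=5$, $E=\R^2$ and
$$X_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The logarithm of $w_k(e^{s_1X_1},e^{s_2X_2})$ is traceless. Its term of lowest degree is
$$s_1^ks_2\,(\operatorname{ad}X_1)^kX_2=2^ks_1^ks_2\begin{pmatrix}0&1\\(-1)^k&0\end{pmatrix}.$$
Expanding the exponential gives $\tr c_{2k,2}(w_k)=(-4)^k$, whereas $c_{2k,2}(1)=0$.

By Lemmas \ref{lem:gv} and \ref{lem:coefficients}(2), the word maps to $LB\Gamma_2$ of $\phi(\gamma)$ and $\phi((f_k)_*\gamma)$ differ on the class $z_{2k,2}$, which has degree $4(2k+2)$. By Lemma \ref{lem:transfer}, $f_k$ is not invisible in degree $8k+8$. By Lemma \ref{lem:equivariance}, it acts non-trivially on $H_{8k+8}(G(\Sigma_g))$.
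\end{proof}

\end{document}
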